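\documentclass[a4paper,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
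\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theor}{Theorem}

\begin{document}

\title{Ihara's lemma and level raising for Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Ihara's lemma for mod $p$ Siegel modular forms of any genus $n$ and any weight, when $p>4n+2$. The only hypothesis on the Hecke eigenvalues is a genericity condition at one prime; the residual Galois representation may be reducible. We deduce level raising theorems for Siegel cusp forms and for the completed cohomology of a definite quaternionic unitary group. The proof multiplies a hypothetical counterexample by theta series of weight $1/2$ and applies the Taylor--Wiles method to the products.
\end{abstract}
\maketitle

\section{Introduction}
This paper extends Ihara's lemma, and its consequences for level raising, from modular curves to Siegel modular varieties. Fix an integer $n\ge 2$, a prime $p>4n+2$ and an integer $N\ge 3$ prime to $p$. Let $F$ be a Siegel modular form over $\overline{\F}_p$ of genus $n$ and level $N$, which is an eigenvector for the Hecke operators of $\Sp_{2n}$ at all primes $v\nmid Np$. It may have any scalar or vector weight, and it need not be cuspidal or lift to characteristic $0$. Let $\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}\in\overline{\F}_p^\times$ be its Satake parameters at $v$. We call $v$ a \emph{level raising prime} if
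\begin{equation}\label{lr}
v \bmod p\ \in\ \{\alpha_i^{\pm1}\}\cup\{\alpha_i^{\pm1}\alpha_j^{\pm1}: i\ne j\}.
\end{equation}
In genus $1$ this would be Ribet's condition $T_v^2=(v+1)^2S_v$. We call $F$ \emph{generic} if there is one prime $v\nmid Np$ at which \eqref{lr} fails and the $2n$ Satake parameters are distinct. This is a version of the condition of Caraiani and Scholze \cite{CS}. It holds, for example, if some element of $\Gal(\overline{\Q}/\Q(\zeta_p))$ has distinct eigenvalues in the $(2n+1)$-dimensional Galois representation of $F$. We will prove the following.

\begin{theor}
Suppose that $F$ is generic, and let $l\nmid 2Np$ be a prime.
\begin{enumerate}
\item The representation of $\Sp_{2n}(\Q_l)$ generated by $F$ has a non-zero Whittaker functional.
\item If $l$ is a level raising prime, there is a Siegel cusp eigenform in characteristic $0$, of some weight and of level $N$ times a power of $l$, which is ramified at $l$ and whose Hecke eigenvalues away from $Npl$ are congruent to those of $F$.
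\end{enumerate}
\end{theor}

The first part is Ihara's lemma, in the form for spherical vectors which Clozel, Harris and Taylor proposed for unitary groups \cite{CHT}. Some hypothesis is needed, as Saito--Kurokawa lifts show. Both parts are deduced from results on the definite unitary group $G$ of rank $n$ over the quaternion algebra ramified at $p$ and $\infty$. On $G$ we can raise the level without changing the weight (Theorem \ref{ribet}). We also show that the $l$-new part of the completed homology of $G$ is free over the Iwasawa algebra, and that a $p$-adic eigenform satisfying \eqref{lr} in characteristic $0$ lies in the Zariski closure of the classical $l$-new forms (Theorem \ref{free}). These are analogues in every rank of the results of Newton \cite{Ne} for $\GL_2$. They are obtained by his duality argument, for which Ihara's lemma was the missing input.

For modular and Shimura curves, see \cite{Ri,DT,MS}. For definite unitary groups over CM fields there are results of Boyer \cite{Bo} and, for banal $p$ and regular semisimple Frobenius at $l$, of Yang \cite{Ya}; Zhao \cite{Zh} treats $p$-adic level raising for $\mathrm{U}(3)$. In genus $2$ there are level raising theorems of Sorensen \cite{So} and Wang \cite{Wa}. When the residual Galois representation has large image, one can often raise the level by automorphy lifting theorems which avoid Ihara's lemma \cite{Gee,BLGGT}. We know of no earlier proof of the lemma itself in general genus. Our results concern one odd prime $l$ at a time, and they do not prescribe the monodromy operator at $l$.

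Here is the method. Suppose that $f$ is a mod $p$ form on $G$ with no Whittaker functional at $l$. Theta series of weight $1/2$ can be evaluated at superspecial points, so we can multiply them by translates of $f$. A local calculation shows that one non-zero Hecke operator at $l$ kills the products. Genericity lets us find a non-zero product whose $2n$-dimensional Galois representation $\rhobar$ has large image, whatever the image for $f$ may be. The same local calculation shows that this product is a norm from every Taylor--Wiles level. Hence the Hecke operator at $l$ fails to cut down the dimension of the deformation space of $\rhobar$, which is a contradiction.

Several ingredients are borrowed. Restriction to superspecial points is due to Serre and Ghitza \cite{Se,Gh}. Multiplication by theta series is the Fourier--Jacobi model of \cite{GGP}, and our local calculation follows the unfolding in \cite{GPS}. Forcing large image by local conditions is an idea of Khare and Wintenberger, developed in \cite{KLS}. Manning and Shotton \cite{MS} also prove an Ihara lemma by the Taylor--Wiles method, but they apply it to the given form, which must then have large image. We use Arthur's classification \cite{Ar}, whose proof is completed by the preprints \cite{AGIKMS,HD}.

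\section{Quaternionic forms}
Let $k=\overline{\F}_p$ and let $E$ be a finite extension of $W(k)[1/p]$, enlarged when necessary, with integers $\OO$ and uniformiser $\varpi$. Fix an isomorphism $\overline{E}\cong\C$. For a prime $v\ne p$ put $G_v=\Sp_{2n}(\Q_v)$ and $K_v=\Sp_{2n}(\Z_v)$. Put $G^p=\Sp_{2n}(\A_f^p)$, and let $K\subset G^p$ be the principal congruence subgroup of level $N$. Let $TU$ be the standard Borel subgroup and $W$ the Weyl group. Let $z_i\in T(\Q_v)=(\Q_v^\times)^n$ have $v$ in the $i$th place and $1$ elsewhere. The Satake isomorphism identifies the spherical Hecke algebra $H_v$ over $\OO$ with $\OO[z_1^{\pm1},\dots,z_n^{\pm1}]^W$.

A \emph{system of Hecke eigenvalues} $\m$ is a collection of $\OO$-algebra maps $H_v\to k$, given for almost all $v$. Let $Y$ be a smooth $\OO[G^p]$-module whose invariants under each compact open subgroup are finitely generated over $\OO$. Then $Y$ is the direct sum of its localisations $Y_\m$, and these are $G^p$-stable.

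Let $E_0$ be a supersingular elliptic curve over $k$, and let $G/\Z$ be the unitary group of the standard Hermitian form on $\mathrm{End}(E_0)^n$. A level structure on $E_0$ identifies $G(\A_f^p)$ with $G^p$. Put $\Gamma=G(\Z_{(p)})$ and $\Gamma_p=G(\Z_p)$. As $p-1>2n$, the group $G(\Q)$ has no element of order $p$.

\begin{definition}
Let $V$ be a finitely generated $\OO$-module with a continuous action of $\Gamma_p$. We write $A(V)$ for the space of functions $f:G^p\to V$ which are right invariant under an open subgroup and satisfy $f(\gamma g)=\gamma f(g)$ for $\gamma\in\Gamma$.
\end{definition}

The group $G^p$ acts by right translation. For compact open $K'$ the set $\Gamma\backslash G^p/K'$ is finite and the stabilisers have order prime to $p$, so $V\mapsto A(V)^{K'}$ is exact. By strong approximation, each double coset has a representative in $G_2=\Sp_{2n}(\Q_2)$.

Let $X$ be the tower of Siegel moduli spaces over $\OO$ with symplectic level structure prime to $p$. Its members are smooth with geometrically connected fibres \cite{FC}, and $G^p$ acts on it. An algebraic representation $\kappa$ of $\GL_n$ gives a vector bundle on $X$. We write $\MM_\kappa(k)$ for its sections over $k$ and $\CS_\kappa(\OO)$ for its cuspidal sections over $\OO$, in the limit over all levels. When we write $\CS_\kappa(\OO)$, we assume that $\kappa$ is a lattice in an irreducible representation with highest weight $\kappa_1\ge\dots\ge\kappa_n>n$.

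The abelian variety $E_0^n$ gives a point $x_0\in X(k)$ with stabiliser $\Gamma$. The action of $\Gamma$ on the Hodge bundle at $x_0$ extends to a map from $\Gamma_p$ onto $\mathrm{U}_n(\F_p)\subset\GL_n(k)$, with pro-$p$ kernel. See \cite{Gh} for these facts and for a version of the next proposition.

\begin{proposition}\label{ss}
\begin{enumerate}
\item If $0\ne F\in\MM_\kappa(k)$, there is a finite dimensional $V$ over $k$ and a $G^p$-map $k[G^p]F\to A(V)$ which does not kill $F$.
\item Let $V$ be irreducible over $k$ and let $K'\subset G^p$ be neat. There is a $\kappa$ and a $\Gamma$-map from the fibre of $\kappa$ at $x_0$ onto $V$, such that the map $\CS_\kappa(\OO)\to A(V)$, $F\mapsto(g\mapsto (gF)(x_0))$, is surjective on $K'$-invariants.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), let $j$ be the least order of vanishing at $x_0$ of an element of $k[G^p]F$. Taking the term of order $j$ gives a non-zero $\Gamma$-map to $V=\Sym^j\Omega^1_{x_0}\otimes\kappa$. By the Kodaira--Spencer isomorphism, $\Gamma$ acts on $V$ through $\mathrm{U}_n(\F_p)$. Frobenius reciprocity gives a non-zero map to $A(V)$, which cannot kill the generator $F$.

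For (2), $V$ factors through $\mathrm{U}_n(\F_p)$, so by Steinberg's theorem it is a quotient of the reduction of a Weyl module $\kappa$. This remains true after twisting $\kappa$ by $\det^{(p+1)m}$. The orbit of $x_0$ at level $K'$ is the finite set $\Gamma\backslash G^p/K'$. Since $\det$ is ample on the minimal compactification, Serre vanishing shows that for large $m$ every section over this finite set lifts to a cusp form over $\OO$.
\end{proof}

\begin{proposition}\label{gal}
Suppose that $A(V)^K_\m$ or $\CS_\kappa(\OO)^K_\m$ is non-zero. There is a continuous semisimple $r_\m:\Gal(\overline{\Q}/\Q)\to\GL_{2n+1}(k)$, unramified outside $Np$, with the following property. For each $v\nmid Np$, the residual Satake parameters $\alpha_i^{\pm1}$ of $H_v$ on this space, together with $1$, are the eigenvalues of $r_\m(\Frob_v)$.

If $V$ is irreducible over $k$, an element of $A(V)^K$ which is an eigenvector for almost all $H_v$ is an eigenvector for all $H_v$ with $v\nmid Np$.
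\end{proposition}
\begin{proof}
Each eigenform in $\CS_\kappa(\OO)^K\otimes\overline{E}$ has a $(2n+1)$-dimensional Galois representation, which is unramified and matches the Satake parameters at all $v\nmid Np$; see \cite{Ar}, \cite[Theorem 2.1.1]{BLGGT} and \cite[\S2]{KS}. The coefficients of $\prod_i(X-z_i)(X-z_i^{-1})$ generate $H_v$. By Chebotarev's theorem, the finite reduced $\OO$-algebra generated by the $H_v$ on $\CS_\kappa(\OO)^K$ is therefore unchanged if finitely many $v$ are omitted. Now apply Proposition \ref{ss}(2) to the constituents of $V/\varpi$.
\end{proof}

\begin{definition}
A prime $v\ne p$ at which $r_\m$ is unramified is \emph{good} for $\m$ if the $2n$ parameters $\alpha_i^{\pm1}$ at $v$ are distinct and \eqref{lr} fails. We say that $\m$ is \emph{generic} if it has a good prime.
\end{definition}

\section{Jacquet modules}\label{local}
In this section $v\ne p$ is an odd prime, and $T$ and $U$ denote groups of $\Q_v$-points. Let $\psi$ be a character of $\Q_v$ with kernel $\Z_v$, and let $\widetilde{G}_v$ be the metaplectic double cover of $G_v$. It splits over $K_v$ and over $U$. The Weil representation $\omega_v$ acts on the Schwartz functions on row vectors in $\Q_v^n$, and it is defined over $\OO$. The Siegel parabolic subgroup acts by
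$$\omega_v(a)\phi(x)=\chi_\psi(a)|\det a|^{1/2}\phi(xa),\qquad \omega_v(b)\phi(x)=\psi(xb\,{}^t\!x)\phi(x).$$
Here $a$ lies over $\GL_n(\Q_v)$, $b$ is a symmetric matrix, and $\chi_\psi$ is a genuine character of order dividing $4$. The characteristic function $\phi_v^0$ of $\Z_v^n$ is fixed by $K_v$. In the same coordinates, define a character of $U$ by
$$\psi_U=\psi(a_{12}+\dots+a_{n-1,n}-b_{nn}).$$
It is \emph{unramified}, meaning that its kernel on each simple root group is $\Z_v$.

A representation $Y$ of $\widetilde{G}_v$ will be smooth, and either genuine or inflated from $G_v$. We write $J(Y)$ for its normalised Jacquet module along $U$. If $Y$ is genuine we twist by $\chi_\psi^{-1}$, so that $J(Y)$ is always a representation of $T$. The functor $J$ is exact, and we write $\Ind$ for its right adjoint. The genuine spherical Hecke algebra is again $\OO[z_1^{\pm1},\dots,z_n^{\pm1}]^W$. By the definition of the Satake transform, the map $Y^{K_v}\to J(Y)$ is linear over this ring. Let $I_1\subset K_v$ be the pro-$v$ Iwahori subgroup.

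\begin{lemma}\label{iw}
For any representation $Y$ over $k$ or $\C$, the map $Y^{I_1}\to J(Y)^{T\cap I_1}$ is bijective.
\end{lemma}
\begin{proof}
By Jacquet's argument with the Iwahori decomposition, the target is the localisation of the source at $[I_1zI_1]$, for $z$ strictly dominant. Up to a unit, this operator is a product of operators $T_s$ attached to simple affine reflections. The usual calculation in $\SL_2$ gives $T_s^2=v[\dot{s}^2]+c_sT_s$, with $c_s$ in the group algebra of the preimage of $T(\Z_v)$. So each $T_s$ is invertible.
\end{proof}

\begin{lemma}\label{sph}
\begin{enumerate}
\item Let $\pi$ be a $k[G_v]$-module generated by an $H_v$-eigenvector $f\in\pi^{K_v}$. Then the image of $f$ spans the twisted coinvariants $\pi_{U,\psi_U}$.
\item Let $\chi:T\to k^\times$ be unramified, with $\chi(z_i)=\alpha_i$. If the $\alpha_i^{\pm1}$ are distinct and \eqref{lr} fails, the representation $\Ind\chi$ of $G_v$ is irreducible.
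\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the coinvariants are spanned by the images of the $z^\nu f$ with $\nu\in\Z^n$, and these vanish unless $\nu$ is dominant. For dominant $\nu$, the image of $[K_vz^\nu K_v]f$ is a power of $v$ times that of $z^\nu f$, plus terms with smaller dominant exponent. The claim follows by induction.

For (2), $(\Ind\chi)^{I_1}\cong J(\Ind\chi)$ is the sum of the $|W|$ distinct conjugates of $\chi$. The intertwining element of the Iwahori--Hecke algebra for a simple coroot $\beta$ permutes these lines by the reflection in $\beta$. Its square is a unit times $(v-z^\beta)(v-z^{-\beta})$, which acts invertibly. A non-zero subrepresentation has non-zero Jacquet module, so it contains all the $I_1$-invariants. The contragredient of the quotient is then a subrepresentation of $\Ind\chi^{-1}$ with no $I_1$-invariants, and so it is zero.
\end{proof}

The next proposition is the local calculation mentioned in the introduction. Fix a finite subgroup $\Xi\subset k^\times$ containing $\F_{p^2}^\times$, and put
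$$\Phi=\prod_{i=1}^n(z_i^{|\Xi|}-1)(z_i^{-|\Xi|}-1).$$

\begin{proposition}\label{bz}
Let $\pi$ be a representation of $\widetilde{G}_v$ over $k$ or $\C$. Then $J(\pi\otimes\omega_v)$ has a $T$-submodule $J_0\cong\pi_{U,\psi_U}\otimes C_c^\infty(T)$, with the following properties.
\begin{enumerate}
\item If $\pi$ is supercuspidal over $\C$, then $J_0=J(\pi\otimes\omega_v)$.
\item If $\pi$ is as in Lemma \ref{sph}(1), with Satake parameters in $\Xi$, then a power of $\Phi$ kills $J(\pi\otimes\omega_v)/J_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U_j\subset U$ be the unipotent radical of the parabolic subgroup with Levi factor $\GL_j\times\Sp_{2n-2j}$. We omit twists by powers of $|\cdot|^{1/2}$ and $\chi_\psi$; over $k$ their values lie in $\F_{p^2}^\times$.

The space $(\pi\otimes\omega_v)_{U_n}$ consists of the compactly supported sections of a $\GL_n$-equivariant sheaf on $\Q_v^n$. The stalk at $x$ is the largest quotient of $\pi$ on which $b\in U_n$ acts by $\psi(-xb\,{}^t\!x)$. There are two orbits. The origin gives a quotient $\pi_{U_n}$. The other orbit gives a submodule compactly induced from the mirabolic subgroup, acting on the stalk at $(0,\dots,0,1)$.

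Apply the Bernstein--Zelevinsky filtration \cite[\S3]{BZ}, \cite[III.1]{Vi} to this stalk. We find that $(\pi\otimes\omega_v)_{U_n}$ has a filtration whose graded pieces are parabolically induced from the representations $\pi_j\boxtimes\mathcal{W}_j$ of $\GL_{n-j}\times\GL_j$, for $0\le j\le n$. Here $\mathcal{W}_j$ is the compactly induced Gelfand--Graev representation of $\GL_j$, and $\pi_j$ is the space of Whittaker coinvariants of $\pi_{U_{n-j}}$ for the factor $\Sp_{2j}$. The piece with $j=n$ is the submodule $\pi_{U,\psi_U}\otimes\mathcal{W}_n$. Only the open Bruhat cell contributes to the Jacquet module of $\mathcal{W}_n$, which is therefore $C_c^\infty(T)$. This gives $J_0$ and proves (1).

In case (2), the Iwasawa decomposition shows that the image of $f$ generates $\pi_{U_1}$ under $\GL_1\times\Sp_{2n-2}$. In the spherical Hecke algebra of this group, the central element $z_1$ is a root of $\prod_i(X-z_i)(X-z_i^{-1})\in H_v[X]$. Hence $(z_1^{|\Xi|}-1)^{2n}$ kills $\pi_{U_1}$. For $j<n$ it also kills the Jacquet module of $\pi_j$, which is a quotient of $\pi_{U_1}$. By the geometric lemma \cite[\S5]{BZ}, \cite[II.2]{Vi}, the Jacquet module of the $j$th piece has a finite filtration, each step of which is killed by $(z_i^{|\Xi|}-1)^{2n}$ for some $i$. This proves (2).
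\end{proof}

An irreducible genuine representation $\sigma$ over $\C$ has a Langlands parameter $\varphi_\sigma:W_{\Q_v}\times\SL_2(\C)\to\Sp_{2n}(\C)$, defined by theta correspondence with odd orthogonal groups \cite{GS}. Its \emph{infinitesimal parameter} is $x\mapsto\varphi_\sigma(x,\mathrm{diag}(|x|^{1/2},|x|^{-1/2}))$. This is compatible with parabolic induction \cite{Ku,Mo}. We normalise the correspondence so that the constituents of the genuine representation $\Ind(\chi_1\otimes\dots\otimes\chi_n)$ have infinitesimal parameter $\bigoplus_i(\chi_i\oplus\chi_i^{-1})$.

\begin{lemma}\label{sc}
Suppose that $v>2n$. There is an irreducible genuine representation $\sigma$ over $\C$, and an idempotent $e_\sigma$ in the genuine Hecke algebra of $\widetilde{G}_v$ over $\OO$, such that:
\begin{enumerate}
\item the restriction of $\varphi_\sigma$ to wild inertia is a sum of $2n$ distinct characters, permuted transitively by inertia;
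\item $e_\sigma$ kills every irreducible genuine representation over $\C$ other than $\sigma$;
\item $e_\sigma(\pi\otimes\omega_v)\ne0$ for every unramified principal series $\pi=\Ind\chi$ of $G_v$ over $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=\Q_v(y)$ with $y^{2n}=v$, and let $M_0=\Q_v(y^2)$. Take a character of $M^\times$ of conductor $y^2$ whose restriction to $M_0^\times$ is the quadratic character of $M/M_0$. Its induction $\varphi$ to $W_{\Q_v}$ is symplectic and has the property in (1). Local descent gives a generic square integrable $\sigma$ with parameter a quadratic twist of $\varphi$ \cite[Theorem 3.1 and \S\S4--5]{ILM}. It is supercuspidal, as $\varphi$ is irreducible. Conjugation by $\GSp_{2n}(\Q_v)$ changes the parameter by a quadratic twist \cite[Theorem 12.1]{GS}, so we may assume that $(\sigma^\vee)_{U,\psi_U}\ne0$.

By \cite[Theorem 3.3]{ILM}, the formal degree of $\sigma$ is $(2\gamma(1,\Sym^2\varphi,\psi))^{-1}$, for a Haar measure in which the volume of $I_1$ is a power of $v$. Inertia acts irreducibly on $\varphi$, so it has no invariants in $\Sym^2\varphi$. The gamma factor is therefore an epsilon factor, equal up to sign to a power of $v^{1/2}$. Thus the formal degree $d$ lies in $\OO^\times$.

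A non-zero matrix coefficient of $\sigma$ takes finitely many values. After translating and scaling it, and enlarging $E$, we get a matrix coefficient $\beta$ with values in $\OO$ and $\beta(1)=1$. By Schur orthogonality, $e_\sigma=d\,\beta(g^{-1})\,dg$ is an idempotent which satisfies (2) and does not kill $\sigma$.

Lift $\chi$ to $\OO$. Over $\C$, Proposition \ref{bz}(1) gives
$$\Hom(\Ind\chi\otimes\omega_v,\sigma)=\Hom_T(J(\sigma^\vee\otimes\omega_v),\chi^{-1})\ne0.$$
So $e_\sigma$ cuts out a non-zero direct summand of the free $\OO$-module $\Ind\chi\otimes\omega_v$. Reducing modulo $\varpi$ gives (3).
\end{proof}

\section{Theta series}\label{theta}
Fix a positive integer $c$ prime to $p$, and let $\psi$ be the character of $\A/\Q$ with real component $e^{2\pi icx}$. Section \ref{local} applies at the primes $v\nmid 2cp$. Let $\widetilde{G}^p$ be the metaplectic cover of $G^p$, and let $\omega$ be its Weil representation on the $\OO$-valued Schwartz functions on $(\A_f^p)^n$. Any local component of $\phi\in\omega$ which we do not specify is the characteristic function of $\Z_v^n$. The theta series
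$$\theta_\phi(\tau)=\sum_{x\in\Z_{(p)}^n}\phi(x)\,e^{2\pi ic\,x\tau\,{}^t\!x}$$
is a holomorphic form of weight $\det^{1/2}$ and level prime to $p$, and $\phi\mapsto\theta_\phi$ is $\widetilde{G}^p$-equivariant. By the $q$-expansion principle, a product $\theta_\phi\theta_{\phi'}$ is a form of weight $\det$ over $\OO$. We can evaluate it at $x_0$, after choosing a differential on $E_0$.

\begin{lemma}\label{nonvan}
There is a $\phi^*\in\omega$ such that the linear form $\lambda(\phi)=(\theta_\phi\theta_{\phi^*})(x_0)$ on $\omega/\varpi$ has the following property. Let $P$ be a finite set of primes not dividing $2p$, and let $\phi_P$ be a non-zero element of $\bigotimes_{v\in P}\omega_v/\varpi$. Then $\lambda(\phi_2\otimes\phi_P)\ne0$ for some $\phi_2\in\omega_2/\varpi$.
\end{lemma}
\begin{proof}
We first treat the analogous statement in genus $1$. Choose a non-zero rational number $x$, integral outside $P$, with $\phi_P(x)\ne0$. Let $\phi_2$ be the characteristic function of a compact open neighbourhood of $x$ which does not contain $-x$, and put $\phi=\phi_2\otimes\phi_P$. Then $\theta_\phi$ has non-zero $q$-expansion modulo $\varpi$, so $\theta_\phi^2$ is a non-zero modular form of weight $1$ over $k$.

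The Hasse invariant has weight $p-1>1$ and simple zeros. Hence $\theta_\phi^2$ is non-zero at some supersingular point. Any two supersingular curves are related by a quasi-isogeny of degree $1$, so by strong approximation we may take this point to be a translate of $x_0$ by $\SL_2(\Q_2)$. After changing $\phi_2$ we have $\theta_\phi^2(x_0)\ne0$. Let $\phi^*$ be one fixed function with this last property. Then $\lambda(\phi)^2=\theta_\phi^2(x_0)\theta_{\phi^*}^2(x_0)\ne0$, as required.

In genus $n$, take the $n$th tensor power of this $\phi^*$. Theta series factor on the locus of products of elliptic curves, so $\lambda$ is the $n$th tensor power of the linear form in genus $1$. A tensor product of pairings with trivial left kernel has trivial left kernel.
\end{proof}

Fix $V$ and $\kappa$ as in Proposition \ref{ss}(2). Let $L$ be the $\OO$-span of the products $F\theta_\phi$, for $F\in\CS_\kappa(\OO)$ and $\phi\in\omega$. It is a $\widetilde{G}^p$-stable module of holomorphic cusp forms of weight $\kappa\otimes\det^{1/2}$. Multiplication by $\theta_{\phi^*}$ embeds $L$ in $\CS_{\kappa\otimes\det}(\OO)$, so the invariants of $L$ under any compact open subgroup are finitely generated.

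\begin{definition}
For $h\in L$, let $\ev(h):\widetilde{G}^p\to V$ send $g$ to the image in $V$ of $((gh)\theta_{\phi^*})(x_0)$. For $f\in A(V)$ and $\phi\in\omega$, let $\mu(f\otimes\phi):\widetilde{G}^p\to V$ be the function $g\mapsto f(g)\lambda(g\phi)$.
\end{definition}

Both $\ev$ and $\mu$ are equivariant for right translation. If $F\in\CS_\kappa(\OO)$ lifts $f$, then
\begin{equation}\label{lift}
\mu(f\otimes\phi)=\ev(F\theta_\phi).
\end{equation}
This will give us Galois representations for the functions $\mu(f\otimes\phi)$. We use geometric Frobenius elements, and write $\epsilon$ for the cyclotomic character.

\begin{proposition}\label{galmp}
Let $\sigma'$ be a cuspidal automorphic representation of the metaplectic group which contributes to $L$. Suppose that at some prime $w$ it is the representation $\sigma$ of Lemma \ref{sc}. Then there is a continuous $\rho_{\sigma'}:\Gal(\overline{\Q}/\Q)\to\GSp_{2n}(\overline{E})$ with multiplier $\epsilon^{-1}$ such that:
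\begin{enumerate}
\item for $v\ne p$, its Frobenius semisimple Weil--Deligne representation at $v$ is $\varphi_{\sigma'_v}\otimes|\cdot|^{-1/2}$;
\item it is crystalline at $p$, with distinct Hodge--Tate weights depending only on $\kappa$.
\end{enumerate}
\end{proposition}
\begin{proof}
Gan and Ichino attach an Arthur parameter $\Psi$ to $\sigma'$ \cite[Theorem 1.1 and \S3]{GI}. For $r>2n+1$, the theta lift of $\sigma'$ to the split group $\SO_{2r+1}$ occurs in the discrete spectrum with parameter $\Psi\oplus S_{2r-2n}$, where $S_d$ is the $d$-dimensional irreducible representation of the Arthur $\SL_2$. Every member of a local Arthur packet has the infinitesimal parameter of that packet \cite[\S4]{Mo}. By \cite{AG}, the infinitesimal parameter of the local theta lift of $\sigma$ is the sum of $\varphi_\sigma$ and that of $S_{2r-2n}$. Hence $\Psi_w$ has infinitesimal parameter $\varphi_\sigma$. This is irreducible, so $\Psi$ is a single cuspidal representation of $\GL_{2n}(\A)$, of symplectic type.

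For such a parameter, \cite[Theorem 1.4]{GI} says that $\sigma'_v$ has Langlands parameter $\Psi_v$ at every place. (The hypothesis made there on non-split orthogonal groups is proved in \cite{Is}.) Thus $\Psi_p$ is unramified, and $\Psi_\infty$ has the regular algebraic infinitesimal character $\{\pm(\kappa_i+\frac12-i)\}$. We take a Tate twist of the Galois representation of \cite[Theorem 2.1.1]{BLGGT}, which is symplectic by \cite{BC}.
\end{proof}

\section{Ihara's lemma}
We will use the following fact in place of a patching argument.

\begin{lemma}\label{ca}
Let $\mathcal{R}$ be a complete Noetherian local $k$-algebra with residue field $k$, and let $d>\dim\mathcal{R}$. There is an $m\ge1$ such that, for all $y_1,\dots,y_d$ in the maximal ideal,
$$(y_1\cdots y_d)^{p^m-1}\in(y_1^{p^m},\dots,y_d^{p^m}).$$
\end{lemma}
\begin{proof}
Suppose first that $\mathcal{R}$ is reduced. Huneke's uniform Brian\c{c}on--Skoda theorem \cite[Theorem 4.13]{Hu} gives a constant $C$ such that $\overline{\mathfrak{a}^j}\subset\mathfrak{a}^{j-C}$ for all ideals $\mathfrak{a}$ and all $j\ge C$, where the bar denotes integral closure. Since $k$ is infinite, $(y_1,\dots,y_d)$ has a reduction $\mathfrak{a}$ with at most $d-1$ generators. Take $m$ with $p^m-1>C$. Our monomial lies in $\mathfrak{a}^{d(p^m-1)-C}$, and this exponent exceeds $(d-1)(p^m-1)$. So it lies in the ideal generated by the $p^m$th powers of the generators of $\mathfrak{a}$, which is contained in $(y_1^{p^m},\dots,y_d^{p^m})$.

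In general, choose $b$ such that $x^{p^b}=0$ for every nilpotent $x$. The relation holds modulo the nilradical, and raising it to the power $p^b$ shows that $m+b$ works.
\end{proof}

\begin{theorem}\label{ihara}
Let $Y$ be $\MM_\kappa(k)$, or $A(V)$ with $V$ finite dimensional over $k$. Let $\m$ be generic, let $l\ne p$ be an odd prime, and let $\psi_U$ be an unramified character of $U(\Q_l)$. Then the map $Y_\m^{K_l}\to Y_{U,\psi_U}$ is injective.
\end{theorem}

The proof occupies the rest of this section. Twisted coinvariants form an exact functor. So Proposition \ref{ss}(1) and d\'evissage reduce us to the case $Y=A(V)$ with $V$ irreducible. Suppose that the kernel is non-zero. It is stable under $G^{p,l}=\Sp_{2n}(\A_f^{p,l})$, so for some $N$ prime to $pl$ it contains an eigenvector $f\in A(V)^K$ for all $H_v$ with $v\nmid Npl$. By Proposition \ref{gal}, $f$ is also an eigenvector for $H_l$. By Lemma \ref{sph}(1), the representation $\pi_l=k[G_l]f$ has
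$$(\pi_l)_{U,\psi_U}=0.$$

The $T(\Z_l)$-orbits of unramified characters of $U(\Q_l)$ correspond to the square classes in $\Z_l^\times$. We can therefore choose the integer $c$ of section \ref{theta} prime to $l$, and assume that $\psi_U$ is the character of section \ref{local}. Let $S$ be the set of primes dividing $2cNp$. Fix $\kappa$ and a lift $F\in\CS_\kappa(\OO)^K$ of $f$. As $r_\m$ has finite image, we can take the group $\Xi$ to contain the Satake parameters of $f$ at every prime outside $S$.

\begin{lemma}\label{torsion}
There is a power $s$ of $\Phi$ which, acting as a spherical Hecke operator of $\widetilde{G}_l$, kills $\mu(f'\otimes\phi)$ whenever $f'\in k[G^{p,l}]f$ and $\phi$ has component $\phi_l^0$ at $l$.
\end{lemma}
\begin{proof}
By Proposition \ref{bz}, a power $s$ of $\Phi$ kills $J(\pi_l\otimes\omega_l)$. By Lemma \ref{iw}, it kills $f\otimes\phi_l^0$. There is a $\widetilde{G}_l$-map on $\pi_l\otimes\omega_l$ taking this vector to $\mu(f'\otimes\phi)$.
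\end{proof}

Next we choose some auxiliary primes. Let $M_\m$ be the number field cut out by $r_\m$ and $\epsilon \bmod p$. It is unramified outside $S$, and whether a prime is good depends only on its Frobenius class in $M_\m$. Choose a good prime $w>2n$ outside $S\cup\{l\}$. Choose a prime $t>4^{n+1}$ outside $S\cup\{w\}$ which does not divide $|\Xi|$. Then $\Q(\zeta_t)$ is linearly disjoint from $M_\m$.

There are finitely many number fields $M$ of degree at most $2n$ which are unramified outside $S\cup\{w\}$ and ramified at $w$; one of them is $\Q(\sqrt{w})$. None is contained in $M_\m(\zeta_t)$, which is unramified at $w$. By Chebotarev's theorem we can choose distinct good primes $v_M\equiv1\bmod t$, outside $S\cup\{l,w\}$, such that $v_M$ does not split completely in $M$. Let $P$ consist of $w$ and the $v_M$.

Let $e_w$ be the idempotent of Lemma \ref{sc}. For $v=v_M$, choose a faithful character $\iota$ of the group $\mu_t\subset\Z_v^\times$ of $t$th roots of unity. Let $e_v$ be the idempotent of the character of $\mu_t^n\ltimes I_1$ which is trivial on $I_1$ and sends $(u_i)$ to $\prod_i\iota(u_i)^{4^i}$. Put $e=\prod_{v\in P}e_v$. We use subscripts $P$ for products over $P$.

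\begin{lemma}\label{x}
After translating $f$ and $F$ by an element of $G_2$, there are $\xi\in e(k[G_P]f\otimes\omega_P)$ and $\phi_2\in\omega_2$ such that $x=\mu(\xi\otimes\phi_2)$ is non-zero.
\end{lemma}
\begin{proof}
The Jacquet module of $k[G_P]f$ is generated under the torus by the image of $f$. It is finite dimensional, and it is non-zero by Lemma \ref{iw}. So it has an unramified quotient character $\otimes\chi_v$, with the Satake parameters of $f$. By Frobenius reciprocity and Lemma \ref{sph}(2), $k[G_P]f$ surjects onto $\bigotimes_{v\in P}\Ind\chi_v$.

Each $e_v(\Ind\chi_v\otimes\omega_v)$ is non-zero. For $v=w$ this is Lemma \ref{sc}. For $v\ne w$ it follows from Lemma \ref{iw} and Proposition \ref{bz}, as a principal series has a Whittaker functional. We can therefore choose $\xi\ne0$.

Write $\xi=\sum f_j\otimes\phi^{(j)}$, with $f_1\ne0$ and the $\phi^{(j)}$ linearly independent over $k$. By strong approximation, we may assume after translation by $G_2$ that $f_1(1)\ne0$. Then $\sum f_j(1)\otimes\phi^{(j)}$ is a non-zero element of $V\otimes\omega_P$. Lemma \ref{nonvan} gives a $\phi_2$ with $x(1)\ne0$.
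\end{proof}

By \eqref{lift}, $x=\ev(h)$ for some $h\in eL$ fixed by $K_v$ for all $v\notin S\cup P$. Decompose $eL$ and $\ev(eL)$ according to the systems of mod $\varpi$ eigenvalues $\n$ of the genuine spherical Hecke algebras. Fix $\n$ such that the component $x_\n$ is non-zero. Proposition \ref{galmp} applies to every $\sigma'$ contributing to $(eL)_\n$, and the $\rho_{\sigma'}$ have a common semisimple reduction $\rhobar$. It is unramified outside $S\cup P$. By Lemma \ref{sc}(1), inertia at $w$ acts irreducibly on it. Hence we may regard $\rhobar$ as taking values in $\GSp_{2n}(k)$. Let $\g=\mathfrak{sp}_{2n}(k)$, with the adjoint action.

\begin{lemma}\label{image}
For each $m\ge1$, the group $\mathcal{G}_m=\rhobar(\Gal(\overline{\Q}/\Q(\zeta_{p^m})))$ acts irreducibly on $\g$, and $H^1(\mathcal{G}_m,\g)=0$. It contains an element $g$ with eigenvalues $\zeta^{\pm4^i}$ $(1\le i\le n)$, where $\zeta$ has order $t$.
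\end{lemma}
\begin{proof}
Let $v=v_M$. Since $e_v\sigma'_v\ne0$, Lemma \ref{iw} embeds $\sigma'_v$ in a principal series $\Ind\chi$ with $\chi_i=\iota^{4^i}$ on $\mu_t$. The characters $\chi_i^{\pm1}$ are distinct on inertia, so $\rho_{\sigma'}$ is a direct sum of characters at $v$. Thus the decomposition group at $v$ has abelian image under $\rhobar$, and the image of inertia contains an element $g_v$ with the stated eigenvalues. All conjugates of $g_v$ under the image of $\rhobar$ lie in $\mathcal{G}_m$.

We claim that $\rhobar$ is not induced from any field $M'\ne\Q$. Suppose that it is, and consider the permutation action on the blocks. Inertia at $w$ acts transitively, so $M'$ is ramified at $w$. Each $g_v$ has prime order $t>2n$, so it preserves every block. The blocks are then sums of eigenlines of $g_v$, and so are stable under the decomposition group at $v$. Hence every $v_M$ splits completely in $M'$. But then $M'$ is one of our fields $M$, contradicting the choice of $v_{M'}$.

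Let $g$ be one of the $g_v$, and let $\mathcal{G}\subset\mathcal{G}_m$ be the subgroup generated by its conjugates. The restriction of $\rhobar$ to $\mathcal{G}$ is multiplicity free, so it is irreducible by Clifford's theorem and the claim.

The integers $\pm4^i\pm4^j$ $(i<j)$ and $\pm2\cdot4^i$ are distinct and non-zero modulo $t$. Hence every $g$-stable subspace of $\g$ is stable under the maximal torus containing $g$. So every $\mathcal{G}$-stable subspace is stable under the connected algebraic group $\mathcal{H}$ generated by the corresponding conjugates of this torus. As $\mathcal{H}\supset\mathcal{G}$ acts irreducibly on $k^{2n}$, it is reductive. As $p>3$, its roots form a closed subsystem of $C_n$, so it is a product of groups $\Sp_{2a}$ and $\GL_b$. Irreducibility forces $\mathcal{H}=\Sp_{2n}$, which acts irreducibly on $\g$.

Finally, an irreducible finite subgroup of $\GL_d(k)$ has no first cohomology with coefficients in $\mathfrak{sl}_d$ when $p\ge2(d+1)$ \cite{GHTT}. This applies to $\mathcal{G}_m$, and $\g$ is a direct summand of $\mathfrak{sl}_{2n}$.
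\end{proof}

We now set up the deformation theory of $\rhobar$, always with multiplier $\epsilon^{-1}$. Put $\Sigma=S\cup P\cup\{l\}$ and $j=|\Sigma|\dim\g$. For $v\in\Sigma$ define a quotient $R_v$ of the local lifting ring as follows.
\begin{itemize}
\item $R_l$ classifies unramified lifts.
\item $R_p$ is the reduced $\OO$-flat quotient for crystalline lifts with the weights of Proposition \ref{galmp}.
\item For other $v$, $R_v$ is the maximal reduced $\OO$-flat quotient.
\end{itemize}
By \cite[Theorem A]{BG}, $R_v/\varpi$ has dimension $\dim\g$ for $v\ne p$, and $\dim\g+n^2$ for $v=p$. Let $R^{\mathrm{loc}}$ be the completed tensor product of the $R_v$.

Regard the polynomial $s$ of Lemma \ref{torsion} as a conjugation invariant function on $\Sp_{2n}$. Evaluating it at $l^{-1/2}\rho(\Frob_l)$ gives an element $s\in R_l$. The ring $R_l/\varpi$ is a completed local ring of the smooth connected variety $\Sp_{2n}/k$, so it is a domain in which $s\ne0$. Therefore
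\begin{equation}\label{dim}
\dim R^{\mathrm{loc}}/(\varpi,s)\le j+n^2-1.
\end{equation}

For a finite set of primes $Q$ disjoint from $\Sigma$, let $R_Q$ classify deformations which are unramified outside $\Sigma\cup Q$ and satisfy these conditions at $\Sigma$. Adding $\Sp_{2n}$-framings at $\Sigma$ gives an $R^{\mathrm{loc}}$-algebra isomorphic to $R_Q[[u_1,\dots,u_j]]$.

\begin{lemma}\label{tw}
There is an integer $q\ge n$ such that, for each $m\ge1$, we can find a set $Q$ of $q$ primes with the following properties. Each $v\in Q$ is $1$ modulo $p^m$, with $\rhobar(\Frob_v)$ conjugate to $g$. The ring $R_Q[[u_1,\dots,u_j]]$ is topologically generated over $R^{\mathrm{loc}}$ by $nq-n^2$ elements.
\end{lemma}
\begin{proof}
This is the usual argument. Take $q\ge n$ at least the dimension of the space of classes in $H^1(\Q,\g(1))$ unramified outside $\Sigma$. Let $M_m$ be the field cut out by $\rhobar$ over $\Q(\zeta_{p^m})$. By Lemma \ref{image} and inflation--restriction, $H^1(\Gal(M_m/\Q),\g(1))=0$. So a non-zero class $[b]$ restricts to a non-zero homomorphism on $\Gal(\overline{\Q}/M_m)$, and its image spans $\g$. We can thus find $\gamma\in\Gal(\overline{\Q}/\Q(\zeta_{p^m}))$ with $\rhobar(\gamma)=g$ and $b(\gamma)\notin(g-1)\g$. By Chebotarev's theorem there is a prime $v$ of the required kind at which $[b]$ is locally non-trivial. Repeating this, we obtain a set $Q$ for which the dual Selmer group vanishes.

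The Greenberg--Wiles formula now shows that the relative tangent space has dimension
$$\sum_{v\in Q}\dim H^0(\Q_v,\g(1))-\dim H^0(\mathbb{R},\g)=nq-n^2.$$
Here we use that $g$ is regular semisimple, and that complex conjugation has multiplier $-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ihara}]
Put $\mathcal{R}=R^{\mathrm{loc}}[[X_1,\dots,X_{nq-n^2}]]/(\varpi,s)$ and $d=nq+j$. By \eqref{dim}, $\dim\mathcal{R}<d$. Take $m$ as in Lemma \ref{ca} (any $m$, if $\mathcal{R}=0$), and then $Q$ as in Lemma \ref{tw}. From now on $J$ is the Jacquet functor at all the primes of $Q$. Let $\Delta\cong(\Z/p^m)^{nq}$ be the $p^m$-torsion subgroup of $T_Q=\prod_{v\in Q}T(\Q_v)$, and put $N_\Delta=\sum_{\delta\in\Delta}\delta$.

Let $L_Q\subset(eL)_\n$ be the submodule fixed by $K_v$ for all $v\notin S\cup P\cup Q$. At each finite level its Hecke algebra is reduced and $\OO$-flat. As $\rhobar$ is irreducible, Carayol's lemma and Proposition \ref{galmp} give a deformation of $\rhobar$ to this algebra. Thus $R_Q$ acts on $L_Q$ through Hecke operators, and hence acts on $\ev(L_Q)$. The element $s\in R_Q$ acts as the operator of Lemma \ref{torsion}. Let $Z\subset\ev(L_Q)$ be its kernel.

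We first describe the action of $T_Q$. For $v\in Q$, we have $v\equiv1\bmod p$ and $g$ has distinct eigenvalues. So the universal deformation at $v$, twisted by $|\cdot|^{1/2}$, is a sum of $2n$ characters $\eta:\Q_v^\times\to R_Q^\times$, and the values $\eta(v)$ are residually distinct. The module $J(L_Q)$ embeds in a sum of Jacquet modules of representations $\sigma'$. By Proposition \ref{galmp}, each $J(\sigma'_v)$ is a direct sum of characters of $T(\Q_v)$ whose components are specialisations of the $\eta$. Hence each $z_i$ at $v$ is a root of $\prod_\eta(X-\eta(v))$. Decomposing according to these roots, we find that $J(L_Q)$ is a finite direct sum of submodules, on each of which $T_Q$ acts by a character with values in $R_Q^\times$. The same then holds for the subquotient $J(Z)$. Residually each $\eta(v)$ is $\pm\zeta^{\pm4^i}$, which is not in $\Xi$. So the polynomial $\Phi$, at any $v\in Q$, acts invertibly on $J(Z)$.

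We claim that $N_\Delta$ does not kill $J(Z)$. For $v\in Q$ let $\pi_v=k[G_v/K_v]\otimes_{H_v}k$, where $H_v$ acts on $k$ as it does on $f$. Let $Y_Q=\bigotimes_{v\in Q}(\pi_v\otimes\omega_v)$, with its spherical vector $y_0$. Define
$$Y_Q\longrightarrow\ev(eL)_\n,\qquad g_Q\otimes\phi_Q\longmapsto\mu(g_Q\xi\otimes\phi_2\otimes\phi_Q)_\n,$$
where $g_Q\in G_Q$ acts on the factor of $\xi$ lying in $A(V)$. This map is equivariant for $\prod_{v\in Q}\widetilde{G}_v$ and sends $y_0$ to $x_\n$. Its image lies in $\ev(L_Q)$, by \eqref{lift} applied to translates of $F$. It therefore lies in $Z$, by Lemma \ref{torsion}.

By Proposition \ref{bz}, some product $\Phi_Q$ of powers of the polynomials $\Phi$ at the primes of $Q$ maps $J(Y_Q)$ into a direct sum of copies of $C_c^\infty(T_Q)$. This is a free $k[\Delta]$-module, so its $\Delta$-invariant elements are norms. As $y_0$ is $\Delta$-invariant, we obtain $\Phi_Qy_0\in N_\Delta J(Y_Q)$, and hence $\Phi_Qx_\n\in N_\Delta J(Z)$. But $x_\n$ is non-zero in $J(Z)$ by Lemma \ref{iw}, and $\Phi_Q$ acts invertibly. This proves the claim.

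Choose one of our summands of $J(Z)$ which is not killed by $N_\Delta$, and let $\overline{R}$ be the image of $R_Q$ in its endomorphism ring. Both $\varpi$ and $s$ vanish in $\overline{R}$, so $\overline{R}[[u_1,\dots,u_j]]$ is a quotient of $\mathcal{R}$. Let $\delta_1,\dots,\delta_{nq}$ be a basis of $\Delta$, and let $y_i\in\overline{R}$ be the element by which $\delta_i-1$ acts. Then $y_i^{p^m}=0$, whereas $\prod_iy_i^{p^m-1}=N_\Delta\ne0$. Consequently
$$(y_1\cdots y_{nq}u_1\cdots u_j)^{p^m-1}\notin(y_1^{p^m},\dots,y_{nq}^{p^m},u_1^{p^m},\dots,u_j^{p^m})$$
in $\overline{R}[[u_1,\dots,u_j]]$. Lifting these $d$ elements to $\mathcal{R}$ contradicts Lemma \ref{ca}.
\end{proof}

\section{Newforms and completed cohomology}
We return to a fixed level $N$ and a prime $l\nmid 2Np$, and write $K=K^lK_l$. Fix an unramified character $\psi_U$ of $U(\Q_l)$. Let $b\in\GSp_{2n}(\Q_l)$ be a diagonal element on which every simple root takes the value $l$. Put $K'=b^{-1}K_lb$, and let $K'_1$ be the kernel of $K'\to\Sp_{2n}(\F_l)$. Then $I=(K_l\cap K')K'_1$ is an Iwahori subgroup.

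The pro-$l$ group $C=b^{-1}I_1b$ is the product of $C\cap U$ and its intersection with the opposite Borel subgroup, and the second factor lies in $K_l$. The character $\psi_U$ extends to a character of $C$ trivial on the second factor. Let $e_C$ be its idempotent, and let $e_1$ be the idempotent of the trivial character of $K'_1$. If $p\nmid[K':I]$, the sign character of $\OO[I\backslash K'/I]$ also has an idempotent $e_{\mathrm{St}}$.

\begin{definition}
Let $Y$ be a smooth $\OO[G_l]$-module. We define a submodule $Y^\sharp$ and maps
$$i:Y^{K_l}\to Y^\sharp,\qquad i^\dagger:Y^\sharp\to Y^{K_l}.$$
If $p\nmid[K':I]$, we put $Y^\sharp=e_{\mathrm{St}}Y^I$ and $i=e_{\mathrm{St}}e_1$, and $i^\dagger$ is the trace from $K_l\cap K'$. Otherwise we put $Y^\sharp=e_CY$ and $i=e_C$, and $i^\dagger$ is the trace from $K_l\cap C$.
\end{definition}

If $Y$ is a $G^p$-module, we abbreviate $(Y^{K^l})^\sharp$ to $Y^\sharp$, so that $i$ maps $Y^K$ to $Y^\sharp$.

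\begin{lemma}\label{ii}
\begin{enumerate}
\item If $y\in Y^{K_l}$ and $i(y)=0$, then $y$ maps to zero in $Y_{U,\psi_U}$.
\item The map $i^\dagger i$ is given by an element of $H_l$. This element vanishes at every Satake parameter, in $k^\times$ or in $\OO^\times$, for which $l$ is one of the $\alpha_i^{\pm1}$ or $\alpha_i^{\pm1}\alpha_j^{\pm1}$ $(i\ne j)$.
\item Let $\pi$ be an irreducible unitary representation of $G_l$ with $i(\pi^{K_l})\ne0$. Then $i$ and $i^\dagger$ are isomorphisms between $\pi^{K_l}$ and $\pi^\sharp$.
\end{enumerate}
\end{lemma}
\begin{proof}
The idempotent $e_C$ kills any vector fixed by a subgroup of $K'$ strictly containing $I$. So $e_CT_s=-e_C$ on $Y^I$, for each simple reflection $s$ of $K'$. It follows that $e_Ci(y)=e_Cy$ in both cases. The vectors $e_Cy$ and $y$ have the same image in $Y_{U,\psi_U}$, which proves (1).

In (2) the first assertion is clear. For the second, we may lift the parameter to $\OO$, preserving the relation. It is then the parameter of the spherical vector in a representation $\pi$ induced from an unramified character of a parabolic subgroup which is not a Borel subgroup. As a representation of $\Sp_{2n}(\F_l)$, the space $\pi^{K'_1}$ is induced from the trivial character of such a parabolic subgroup. It has no generic constituent, so $\pi^\sharp=0$.

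In (3), $\pi$ is a constituent of an unramified principal series, so $\pi^{K'_1}$ is a subquotient of the permutation representation on the flag variety over $\F_l$. Hence $\dim\pi^\sharp\le1$. For a unitary inner product, $i^\dagger$ is a positive multiple of the adjoint of $i$, so both maps are non-zero.
\end{proof}

Fix a generic $\m$, and let $V$ be a finite free $\OO$-module with a continuous action of $\Gamma_p$. Let $A(V)_\m^\new$ be the kernel of $i^\dagger:A(V)_\m^\sharp\to A(V)^K_\m$.

\begin{theorem}\label{ribet}
The map $i:A(V)_\m^K\to A(V)_\m^\sharp$ is injective modulo $\varpi$, and $i^\dagger$ is surjective. If $A(V)^K_\m\ne0$ and $l$ is a level raising prime for $\m$, then $A(V)_\m^\new\ne0$. If $V$ is a lattice in a locally algebraic representation, every automorphic representation of $G(\A)$ contributing to $A(V)_\m^\new$ is ramified at $l$.
\end{theorem}
\begin{proof}
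Injectivity follows from Theorem \ref{ihara} and Lemma \ref{ii}(1). At any level, summing over double cosets, weighted by the inverses of the orders of the stabilisers, gives a perfect pairing between $A(V)$ and $A(V^\vee)$. The spherical Hecke operators are self-adjoint, since $-1\in W$. So the pairing respects localisation at $\m$. It also identifies $A(V)^\sharp$ with the dual of $A(V^\vee)^\sharp$, if we use $\psi_U^{-1}$ for $V^\vee$. The transpose of $i^\dagger$ is then a power of $l$ times $i$. Hence $i^\dagger$ is surjective.

It follows that $A(V)^\new_\m/\varpi$ is the kernel of $i^\dagger$ modulo $\varpi$. If $l$ is a level raising prime and $f\in A(V/\varpi)^K_\m$ is an $H_l$-eigenvector, then $i(f)$ is a non-zero element of this kernel, by Lemma \ref{ii}(2). The last assertion follows from the injectivity of $i$ and Lemma \ref{ii}(3).
\end{proof}

Now let $V$ run through the modules of $\OO$-valued functions on the finite quotients of $\Gamma_p$. Let $\widehat{H}^0(K)_\m$ be the $\varpi$-adic completion of $\varinjlim_V A(V)^K_\m$. This is the completed cohomology of $G$: it is the $\m$-part of the space of continuous $\OO$-valued functions on $G(\Q)\backslash G(\A_f)/K$. Define $\widehat{H}^0(\sharp)_\m$ in the same way from the $A(V)^\sharp_\m$, and let $\widehat{H}^0_{\new,\m}\subset\widehat{H}^0(\sharp)_\m$ be the kernel of $i^\dagger$. The group $G(\Q_p)$ acts on all three spaces. Their $\OO$-duals are the completed homology groups $\widehat{H}_0(K)_\m$, $\widehat{H}_0(\sharp)_\m$ and $\widehat{H}_{0,\m}^\new$.

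\begin{theorem}\label{free}
\begin{enumerate}
\item For every open pro-$p$ subgroup $K_p\subset\Gamma_p$, the module $\widehat{H}_{0,\m}^\new$ is finite free over $\OO[[K_p]]$.
\item The classical forms ramified at $l$ span a dense subspace of $\widehat{H}^0_{\new,\m}[1/p]$.
\item Let $f\in\widehat{H}^0(K)_\m$ be an eigenvector for all $H_v$ with $v\nmid Np$. Suppose that $l$ equals one of the $\alpha_i^{\pm1}$ or $\alpha_i^{\pm1}\alpha_j^{\pm1}$ $(i\ne j)$ formed from its Satake parameters at $l$. Then the Hecke eigenvalues of $f$ away from $l$ occur in $\widehat{H}^0_{\new,\m}$. In particular they lie in the Zariski closure of the classical $l$-new points, in the spectrum of the completed Hecke algebra of $\widehat{H}^0(\sharp)_\m$.
\end{enumerate}
\end{theorem}
\begin{proof}
As $G(\Q)$ has no $p$-torsion, $K_p$ acts freely on the profinite double coset space at any tame level, with finitely many orbits. So $\widehat{H}_0(K)_\m$ and $\widehat{H}_0(\sharp)_\m$ are direct summands of finite free modules over the local ring $\OO[[K_p]]$, and they are free.

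By Theorem \ref{ribet}, $i^\dagger$ is surjective for each $V$. Passing to the limit and completing shows that $i^\dagger$ is surjective on completed cohomology, and that its kernel is the completion of $\varinjlim_V A(V)^\new_\m$. This gives (2). The transpose $\widehat{H}_0(K)_\m\to\widehat{H}_0(\sharp)_\m$ is injective modulo the maximal ideal of $\OO[[K_p]]$, since $i^\dagger$ is surjective at level $K_p$. It is therefore split injective, and its cokernel $\widehat{H}_{0,\m}^\new$ is free.

For (3), Theorem \ref{ribet} and Lemma \ref{ii}(2) show that $i(f)$ is a non-zero element of $\widehat{H}^0_{\new,\m}$. By (2), any element of the completed Hecke algebra which kills all classical $l$-new forms kills $i(f)$.
\end{proof}

It remains to deduce the theorem of the introduction.

\begin{theorem}
Let $F\in\MM_\kappa(k)^K$ be a generic eigenform, and let $l\nmid 2Np$ be a prime.
\begin{enumerate}
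\item For each unramified $\psi_U$, the representation $k[G_l]F$ has a $\psi_U$-Whittaker functional which does not vanish on $F$.
\item If $l$ is a level raising prime, there is a cuspidal automorphic representation $\pi$ of $\Sp_{2n}(\A)$ which is holomorphic discrete series at infinity, has $K^lK_p$-fixed vectors for $K_p=\Sp_{2n}(\Z_p)$, is ramified at $l$, and is congruent to $F$ at all primes $v\nmid Npl$. If $p\nmid[K':I]$, we can take $\pi_l$ to have Iwahori-fixed vectors.
\end{enumerate}
\end{theorem}
\begin{proof}
The first part follows from Theorem \ref{ihara}. For the second, Proposition \ref{ss}(1) and d\'evissage give an irreducible $V$ over $k$ and an eigenvector $f\in A(V)^K_\m$ with the eigenvalues of $F$. As in the proof of Theorem \ref{ribet}, $i^\dagger:A(V)^\sharp_\m\to A(V)^K_\m$ is surjective and kills $i(f)\ne0$. Comparing dimensions, $i:A(V)^K_\m\to A(V)^\sharp_\m$ is not surjective.

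By Proposition \ref{ss}(2) there is a weight $\kappa'$ for which $\CS_{\kappa'}(\OO)^\sharp_\m$ surjects onto $A(V)^\sharp_\m$. So
$$i:\CS_{\kappa'}(\OO)^K_\m\longrightarrow\CS_{\kappa'}(\OO)^\sharp_\m$$
is not surjective either. It is injective modulo $\varpi$, by Lemma \ref{ii}(1) and Theorem \ref{ihara} for $\MM_{\kappa'}(k)$. Its cokernel is thus non-zero and torsion free. By Lemma \ref{ii}(3), representations which are unramified at $l$ do not contribute to this cokernel. Any $\pi$ which does contribute has the required properties, the congruence at every $v\nmid Npl$ coming from Proposition \ref{gal}.
\end{proof}

\end{document}
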